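# Density of hyperbolicity in the real tangent family

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that hyperbolic maps are dense on the real and imaginary axes of the family $\lambda\tan z$, and that a non-periodic kneading sequence is realized by at most one parameter. The interval maps involved have flat turning points, so the known rigidity theorems do not apply. Our proof uses neither puzzles nor complex bounds. It rests on a summability estimate for push-forwards of quadratic differentials.

## 1. Introduction

Chen, Jiang and Keen [CJK2] study the bifurcation locus of meromorphic maps with two asymptotic values. They show that virtual centers, parabolic parameters and Misiurewicz parameters are accessible from the shift locus. The main question behind this program is whether *every* parameter can be approximated by hyperbolic ones, including those with recurrent asymptotic values.

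The basic test case is the family with symmetric asymptotic values, $f_\lambda(z)=\lambda\tan z$, which also supplies the model map of [CJK2]. We call $f_\lambda$ *hyperbolic* if its asymptotic values $\pm i\lambda$ are attracted to attracting cycles. We settle the real case, $\lambda^2\in\mathbb R$.

**Theorem A.** *Hyperbolic parameters are dense in $(\mathbb R\cup i\mathbb R)\setminus\{0\}$.*

The substantial case is $\lambda=it$ with $t>\pi/2$. Here the dynamics is governed by the interval map
$$G_t(x)=|f_{it}^2(x)|=t\tanh(t|\tan x|),$$
which has a flat maximum at each pole of $\tan$. Call $t$ *regular* if no $G_t^n(t)$, $n\ge0$, is a positive multiple of $\pi/2$. Its *kneading sequence* is then $(\lfloor 2G_t^n(t)/\pi\rfloor)_{n\ge0}$.

**Theorem B.** *Two regular parameters $t,\tilde t>\pi/2$ with the same non-periodic kneading sequence are equal.*

In particular, every stable component of the complex tangent family that meets an axis contains hyperbolic maps. Also, the infinitely renormalizable parameter $t_\infty$ of [CJK1] is the only parameter with its kneading sequence. We make no claim about density in the whole $\lambda$-plane.

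### Previous results

Density of hyperbolicity was proved for real quadratic polynomials by Graczyk–Świątek [GS] and Lyubich [L], and for real polynomials by Kozlovski–Shen–van Strien [KSS]. Rempe-Gillen and van Strien [RS] proved it for large classes of real entire functions and circle maps, using [CS]. All these proofs rest on rigidity theorems for critical points of finite order.

For families with a flat critical point, Levin, Shen and van Strien [LSS] proved transversality of critical relations and monotonicity of the kneading sequence. Monotonicity still allows intervals of non-hyperbolic parameters. Levin and Świątek [LS] proved rigidity of the flat maps that arise as limits of renormalization fixed points.

For the tangent family, Keen and Kotus [KK] described the hyperbolic components, and Chen, Jiang and Keen [CJK1, CJK3] proved transversality at virtual centers. Astorg, Benini and Fagella [ABF] proved density of $J$-stability in natural families of finite type meromorphic maps. As far as I know, density of hyperbolicity was not known in any one-parameter family with a recurrent flat turning point.

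### Method

The core of the paper is the following statement.

**Theorem C.** *No open interval in $(\pi/2,\infty)$ consists of regular parameters with the same non-periodic kneading sequence.*

Section 3 proves the summability estimate, and Section 4 derives a scale-invariant form of transversality from it. Sections 5–7 use this to show that a kneading sequence that is constant on an interval has no very long repetitions. For such a sequence, the first $n$ points of the singular orbits of two maps are at Teichmüller distance $O(\log n)$, while $n$ pull-backs contract by a factor $o(1/\log n)$. Section 8 concludes that the maps coincide.

The pull-back and its duality with the push-forward come from Thurston's theory [DH]. Using the push-forward to prove transversality goes back to Epstein, Levin and Tsujii; see [LSS]. Cancellation under exponential push-forwards was used in [HSS]. Section 5 uses Sullivan's shortest-interval argument; see [MS].

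## 2. Notation and standard facts

All parameters lie in a fixed interval $[\pi/2,T]$. Positive constants $c,C$ may depend on $T$ and change from line to line.

### Folding

Let $Q$ be the open first quadrant. Write $d$, $dA$ and $\omega(z,\cdot)$ for its hyperbolic distance, hyperbolic area and harmonic measure. The map $z\mapsto z^2$ identifies $\partial Q\setminus\{\infty\}$ with $\mathbb R$. Intervals $J\subset\partial Q$ and their hyperbolic metrics $d_J$ refer to this coordinate.

Let $F_t(z)\in\overline Q$ be obtained from $it\tan z$ by reflections in the axes, and put $F_t(\infty)=t$. Then
$$F_t(x)=it|\tan x|,\qquad F_t(iy)=t\tanh y,\qquad F_t^2=G_t\ \text{ on }[0,\infty).$$
Put $E=\{k\pi/2:k\ge1\}$ and $\Gamma=\{z\in Q:\operatorname{Re}z\in E\}$. The lines of $\Gamma$ cut $Q$ into half-strips $S_0,S_1,\dots$, and $F_t$ maps each conformally or anticonformally onto $Q$. Their bases in $\partial Q$ are the open intervals
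$$B_0=(i\infty,\pi/2),\qquad B_k=(k\pi/2,(k+1)\pi/2)\quad(k\ge1).$$
We have $F_t(B_0)=(i\infty,t)$, and $F_t(B_k)=(i\infty,0)$ for $k\ge1$.

We also iterate sequences $F_j=F_{t_j}$, writing $z_{j+1}=F_j(z_j)$. Itineraries refer to the $S_k$ in $Q$ and to the $B_k$ on $\partial Q$. A word $w$ of length $n$ determines an inverse branch $\phi_w:Q\to Q$. Its *cylinder* $[w]$ is the open interval, possibly empty, of boundary points whose itinerary begins with $w$. Let $D_w$ be the image of $[w]$ at time $n$.

By reflection and the Schwarz lemma, $\phi_w:J\to\phi_w(J)$ does not expand the hyperbolic metric of an interval $J\subset D_w$. Moreover, $\omega(z,X)\le\omega(\phi_wz,\phi_wX)$ for $X\subset D_w$.

Define the weight
$$u(z)=\min\Big\{1,\frac{\operatorname{dist}(z,\partial Q)}{\operatorname{dist}(z,\Gamma)}\Big\}.$$
For $z\in S_k$,
$$\omega\big(F_tz,\partial Q\setminus F_t(B_k)\big)\le Cu(z),\qquad d(z,\Gamma)\le C\log\frac2{u(z)}.\tag{2.1}$$
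To see this, let $\delta=\operatorname{dist}(z,\Gamma)\le\pi/2$. The harmonic measure is a bounded harmonic function of $z$ that vanishes on $B_k$. It extends by odd reflection to the disk of radius $\delta$ about $z$, which gives the first bound. For the second, travel to $z+(1+i)\delta$ and then horizontally to the line of $\Gamma$ nearest to $z$.

### Real dynamics

For a single map $F=F_t$, put $v_j=F^j(t)$. A point $x\in\partial Q$ is *precritical of order $n$* if $n\ge0$ is least with $F^n(x)\in E\cup\{\infty\}$. Its *later orbit* is $F(x),\dots,F^n(x)$. The endpoints of a cylinder of length $n\ge1$ are precritical of order less than $n$.

Thus $t$ is regular exactly when it is not precritical. In that case no precritical point is periodic. We write $\kappa=\kappa_0\kappa_1\dots$ for the itinerary of $t$. This is the kneading sequence with zeros inserted at the odd positions, and $\kappa_0\ge1$. From $D_{wk}=F(D_w\cap B_k)$ we get by induction:

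**(E)** Each endpoint of $D_w$ is $0$, $\infty$, or a point $v_a$ such that $a<|w|$ and $\kappa_0\dots\kappa_{a-1}$ is a suffix of $w$.

The Schwarzian derivative $SG_t=2-2t^2\sec^4x$ is negative for $t>1$. For $t\ge\pi/2$ and $z=G_t(x)$,
$$S(G_t^{-1})(z)=\frac{2(t^2-\cos^4x)}{(t^2-z^2)^2}\ge\frac1{4(t-z)^2}.\tag{2.2}$$
By the chain rule, the same lower bound holds for inverse branches of all iterates.

We use two standard properties of a diffeomorphism $g$ with $Sg<0$ [MS].

- *Minimum principle:* $|g'|$ has no interior local minimum.
- *Koebe principle:* if the range of $g$ contains the $c|g(D)|$-neighborhood of an interval $g(D)$, then the preimage of that neighborhood contains the $\delta|D|$-neighborhood of $D$, where $\delta=\delta(c)>0$.

Since $G_t'(0)=t^2$ and $G_t(\pi/2)=t$, the minimum principle gives
$$G_t(x)>x\quad\text{on }(0,\pi/2]\qquad(t>\pi/2).\tag{2.3}$$

### Quadratic differentials

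For $x\in\partial Q\setminus\{0,\infty\}$, let $\mathbf e_x=dz^2/(z^2-x^2)$. Let $\mathcal Q$ consist of the finite real combinations $q=\sum a_i\mathbf e_{x_i}$ with $\sum a_i=0$. In the coordinate $z^2$, these are the real rational quadratic differentials whose poles are simple and lie in $\mathbb R\cup\{\infty\}$. Put
$$\|q\|=\int_Q|q|,\qquad\langle q,\chi\rangle=\sum a_i\chi(x_i).$$

The push-forward $F_*q$ is the sum of the pull-backs of $q$ by the inverse branches $Q\to S_k$, conjugated when the branch is anticonformal. It equals the usual push-forward by $it\tan z$, and $\|F_*q\|\le\|q\|$. With $\beta(x)=\sin(2x)/(2x)$, the identity
$$\sum_{k\in\mathbb Z}\frac1{(z+k\pi)^2-x^2}=\frac{\beta(x)}{\sin^2z-\sin^2x}$$
gives
$$(F_t)_*\mathbf e_x=\beta(x)\,(\mathbf e_{F_t(x)}-\mathbf e_t).\tag{2.4}$$
The right side is read as zero for $x\in E$. Note that $1/\beta(x)=d\log F_t(x)/d\log x$.

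We use the following facts from Teichmüller theory [GL, St]. Consider configurations of $n\ge4$ points of $\partial Q$, including $0$ and $\infty$, in a fixed cyclic order and up to scaling.

- The norm of a velocity $(\dot x_i)$ is, up to a constant factor, $\sup|\sum a_i\dot x_i/x_i|/\|q\|$, taken over nonzero $q=\sum a_i\mathbf e_{x_i}\in\mathcal Q$.
- Two distinct configurations are joined by a shortest path of length proportional to $\log K$. It is obtained by stretching the natural coordinates of such a $q$, by $\sqrt K$ horizontally and $1/\sqrt K$ vertically.
- Apart from finitely many, the horizontal trajectories of $q$ in $Q$ are cross-cuts perpendicular to $\partial Q$, and they form $O(n)$ strips. The same holds for vertical trajectories. A horizontal and a vertical trajectory meet at most once in $Q$.

## 3. The summability estimate

**Theorem 3.1.** *There are $N\ge2$ and $C$ such that, for every sequence $t_j\in[\pi/2,T]$ and every $q_0\in\mathcal Q$, the differentials $q_{j+1}=(F_j)_*q_j$ satisfy*
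$$\sum_{j\ge0}\int_Qu^N|q_j|\le C\|q_0\|.$$

The idea is that mass on which $u$ is not small sends a definite proportion far to the right, where a definite proportion cancels.

*Proof.* For $L\in\pi\mathbb N$, let $\Omega=\{z\in Q:\operatorname{Re}z>L\}$. Call a word *low* if all its half-strips lie outside $\Omega$.

**Step 1: orbits up to their first visit to $\Omega$.** Let $\Psi(z)$ be the sum of $u(z_j)^N$ over all $j$ up to and including the first visit of the orbit to $\Omega$, or over all $j$ if there is no visit. We show that there are $N,\alpha,C$, independent of $L$, such that
$$\int_Q\Psi|\varphi|\le CL^\alpha\|\varphi\|\tag{3.1}$$
for every holomorphic quadratic differential $\varphi$ on $Q$.

Call a low word *special* if it is empty, has one symbol, or has the form $k0\dots0$ with $k\ge1$. Let $\Omega_j$ be the union of the pull-backs of $\Omega$ along special words starting at time $j$. We first prove that, for suitable $N$ and $\alpha$,
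$$u(\zeta)^N\le CL^\alpha\int_{\Omega_j}e^{-8d(\zeta,\zeta')}\,dA(\zeta')\qquad(\zeta\in Q\setminus\Omega).\tag{3.2}$$

By (2.1), $\zeta$ is within distance $C\log(2/u(\zeta))$ of a point $\gamma=p+ih$ with $p\in E$ and $p\le L$. There are a special inverse branch $\phi$ and a point $\zeta_1$ with
$$\operatorname{dist}(\zeta_1,\partial Q)\ge c,\qquad d(\phi(\zeta_1),\gamma)\le C,\qquad\|D\phi(\zeta_1)\|\ge c,$$
where the derivative is measured hyperbolically. They are found as follows.

- If $h$ is not small, take the empty word and $\zeta_1=\gamma$.
- If $h$ is small and $p$ is a pole, take $\zeta_1=F_j(\gamma-h)\approx t_j(1+i)/(2h)$.
- If $h$ is small and $p\in\pi\mathbb N$, then $F_j(\gamma-h)\approx t_jh(1+i)$. Near zero, $F_t(z)=it\bar z(1+O(|z|^2))$ with $t\ge\pi/2$. Iterate until the modulus reaches a small fixed size. The errors are geometrically summable, so the resulting point serves as $\zeta_1$.

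A hyperbolic ball of fixed radius about $\zeta_1+2L(1+i)$ lies in $\Omega$, at distance at most $C\log L$ from $\zeta_1$. By Koebe's theorem, the hyperbolic Jacobian of any inverse branch satisfies
$$\operatorname{Jac}(\zeta)\le e^{4d(\zeta,\zeta')}\operatorname{Jac}(\zeta').\tag{3.3}$$
The image of the ball under $\phi$ therefore has area at least $cL^{-C}$ and lies within $C\log(2L/u(\zeta))$ of $\zeta$. This proves (3.2).

Now let $B$ be a hyperbolic unit ball with center $o$. Change variables and apply (3.2) and (3.3). Summing over low words $w$, we get
$$\int_B\Psi\,dA\le C+CL^\alpha\sum_w\int_{\Omega_{|w|}}\operatorname{Jac}_{\phi_w}(\zeta')\int_{\phi_w^{-1}(B)}e^{-4d(\zeta,\zeta')}\,dA(\zeta)\,dA(\zeta').$$
By the Schwarz lemma, $d(\zeta,\zeta')\ge d(o,\phi_w\zeta')-1$ in the inner integral. That integral is therefore at most $Ce^{-2d(o,\phi_w\zeta')}$.

The sets $\phi_w(\Omega)$, for low $w$, are pairwise disjoint, and each word has at most three special suffixes. Hence the sum is at most $C\int_Qe^{-2d(o,z)}dA\le C$. So $\int_B\Psi\,dA\le CL^\alpha$. Inequality (3.1) follows from the sub-mean-value inequality for $|\varphi|$ on hyperbolic unit balls.

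**Step 2: decomposition at visits to $\Omega$.** Fix $n$ and put
$$\Sigma=\sum_{j=0}^n\int_Qu^N|q_j|,\qquad A(L)=\sum_{j=1}^n\int_\Omega|q_j|.$$
Since $\Omega$ is a union of half-strips up to a null set, $\varphi_{j+1}=(F_j)_*(1_\Omega q_j)$ is holomorphic on $Q$. Put $\varphi_0=q_0$. Then $q_j$ is the sum, over $i\le j$, of the push-forwards of $\varphi_i$ along low words. Applying (3.1) to each $\varphi_i$ gives
$$\Sigma\le CL^\alpha\big(\|q_0\|+A(L)\big).\tag{3.4}$$

**Step 3: cancellation in $\Omega$.** Let $j\ge1$ and $L\ge2T$, and write $q_j=q(z)\,dz^2$. By (2.4), $q$ is holomorphic on $\operatorname{Re}z>T$. Also $q(\bar z)=\overline{q(z)}$. We have
$$\|\varphi_{j+1}\|=\int_{S_0}\Big|\sum_{k\ge0}\Big(q(L+k\pi+z)+\overline{q(L+(k+1)\pi-\bar z)}\Big)\Big|.$$
Comparing the sums with integrals along horizontal lines gives
$$\|\varphi_{j+1}\|\le\int_\Omega|\operatorname{Re}q|+C\int_\Omega|q'|.$$

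Next we use the Hardy–Littlewood argument for conjugate functions:
$$\int_\Omega|q|\le\int_\Omega(\operatorname{Re}z-L)|q'|\le C\int_\Omega|\operatorname{Im}q|.$$
The first inequality comes from integrating $q'$ from $+\infty$. The second is the gradient estimate for $\operatorname{Im}q$ on disks of radius $(\operatorname{Re}z-L)/2$, followed by Fubini's theorem.

Since $(\int|\operatorname{Re}q|)^2+(\int|\operatorname{Im}q|)^2\le(\int|q|)^2$, it follows that $\int_\Omega|\operatorname{Re}q|\le(1-c)\int_\Omega|q|$. Cauchy's estimate for $q'$ now yields
$$\|q_j\|-\|q_{j+1}\|\ge c\int_\Omega|q_j|-\frac CL\int_{Q\cap\{\operatorname{Re}z>L/2\}}|q_j|.$$
Summing over $j$ gives $A(L)\le C\|q_0\|+(C/L)A(L/2)$. For a large fixed $L_0\in\pi\mathbb N$, iteration gives
$$A(2^kL_0)\le C\|q_0\|+2^{-k^2/2}A(L_0).\tag{3.5}$$

**Step 4: conclusion.** A small power of $|q|$ is subharmonic. Together with Hölder's inequality, this gives
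$$|q(z)|\le C\int_{|\zeta-z|<1}\min(1,|\operatorname{Im}\zeta|)^N|q(\zeta)|\qquad(\operatorname{Re}z>L_0).$$
Hence $A(L_0)\le C\Sigma$. By (3.4) and (3.5),
$$\Sigma\le C2^{\alpha k}\big(\|q_0\|+2^{-k^2/2}\Sigma\big).$$
For a large fixed $k$ the last term is absorbed on the left. The resulting bound does not depend on $n$. ∎

## 4. Transversality at every scale

A *bump at scale $r$*, where $0<r\le t$, is a smooth real function $\chi$ supported in $[t-r,t+r]\cap[1,\infty)$ with $|\chi^{(k)}|\le C_0r^{1-k}$ for $k\le N+1$. We set $\chi=0$ on the imaginary axis. Constants below may depend on $C_0$, but not on $r$.

**Lemma 4.1.** *For every bump $\chi$ there are a real number $s$ with $|s|\le C$ and a real function $\eta$ on $\partial Q\setminus\{0,\infty\}$ such that $\eta(t)=0$ and*
$$|\langle q,\eta\rangle|\le C\|q\|\quad(q\in\mathcal Q),\qquad\eta(x)=\chi(x)+\beta(x)\eta(F_tx)-s.$$

*Proof.* Extend $\chi$ by the formula $\sum_{k\le N}\chi^{(k)}(x)(iy)^k/k!$, cut off smoothly at $|y|=r$. On $Q$, the extension satisfies
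$$|\bar\partial\chi(z)|\le C(y/r)^N1_{\operatorname{supp}\chi}(z)\le C\,\omega(z,[t,\infty))^N.$$
The Cauchy–Pompeiu formula gives $|\langle q,\chi\rangle|\le C\int_Q|\bar\partial\chi||q|$. By (2.1), $\omega(F_tz,[t,\infty))\le Cu(z)$. Theorem 3.1 therefore shows that
$$\Lambda(q)=\sum_{j\ge0}\langle (F_t)_*^jq,\chi\rangle$$
converges, with $|\Lambda(q)|\le C\|q\|$.

Put $\eta(x)=\Lambda(\mathbf e_x-\mathbf e_t)$. The functional equation, with some constant $s$, follows from (2.4) and $\Lambda(q)=\langle q,\chi\rangle+\Lambda((F_t)_*q)$. Taking $x=\pi/2$ bounds $s$. ∎

Taking $q=\mathbf e_x-\mathbf e_{x'}$ shows that $\eta$ has modulus of continuity $O(h\log(1/h))$ on compact subsets of $(0,\infty)$.

Fix a parameter $t$ and a bump. For a point $x$ depending differentiably on the parameter, define
$$\Delta[x]=\eta(x)-s\,t\frac d{dt}\log\frac xt.$$
Lemma 4.1 and the chain rule give
$$\Delta[t]=0,\qquad\Delta[x]=\chi(x)+\beta(x)\Delta[F_tx].\tag{4.1}$$
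If $x$ is a constant point of $E$, the last term is absent.

**Lemma 4.2.** *Let $a\ge1$ and $0<b<t$ be real points depending differentiably on the parameter. Put $\rho=(t^2-a^2)/(t^2-b^2)$. If $|\rho|\le1$ and $\Delta[b]=0$, then*
$$|\Delta[a]|\le C(t-b)\big(|\dot\rho|+|\rho|^{1/2}\big).$$

*Proof.* Write $d\rho=a_1\,d\log a+a_2\,d\log b+a_3\,d\log t$, and put $q=a_1\mathbf e_a+a_2\mathbf e_b+a_3\mathbf e_t\in\mathcal Q$. In the coordinate $\zeta=(t^2-z^2)/(t^2-b^2)$,
$$q=\frac{\rho(\rho-1)\,d\zeta^2}{2\zeta(\zeta-1)(\zeta-\rho)},$$
so $\|q\|\le C|\rho|^{1/2}$. Now use $a_1\Delta[a]=\langle q,\eta\rangle-st\dot\rho$ and $|a_1|=2a^2/(t^2-b^2)$. ∎

A precritical point continues analytically to nearby parameters, by pulling back along its itinerary.

**Corollary 4.3.** *There are $\epsilon_0,c>0$ with the following property. Let $a$ be a real precritical point of positive order, and let $b$ be the largest real point of its later orbit. If $|\rho|\le\epsilon_0$, then $|\dot\rho|\ge c$.*

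*Proof.* Put $r=\min(t-b,1/2)$. Take a bump that equals $r$ on $|x-t|\le r/2$ and vanishes for $|x-t|\ge r$. By (4.1), $\Delta[b]=0$ and $\Delta[a]=r$. Apply Lemma 4.2. ∎

The case $\rho=0$ recovers the known fact that $v_n(t)$ crosses $E$ transversally at a non-regular parameter of order $n$.

## 5. No long initial repetitions

In Sections 5–8 we suppose that Theorem C fails. Let $I\subset(\pi/2,T)$ be an open interval of regular parameters with the same non-periodic $\kappa$. Let $I'$ be its closed middle third. Constants may now depend on $I$.

**Lemma 5.1.** *There is $\epsilon>0$ such that $|t-a|\ge\epsilon(t-b)$ whenever $t\in I'$ and $a,b$ are as in Corollary 4.3.*

*Proof.* The orbit of $a$ continues over all of $I$. Indeed, continuation could fail only if one of its points reached $t$, and $t$ is never precritical. The points of the orbit have different orders, so they never collide, and $b$ remains the largest real point of the later orbit.

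Thus $\rho$ is defined and nonzero on $I$. If $|\rho|<\min(\epsilon_0,c|I|/3)$ somewhere in $I'$, Corollary 4.3 forces $\rho$ to vanish in $I$. ∎

**Proposition 5.2.** *There is an integer $M_0$ such that every prefix of $\kappa$ with period $l$ has length at most $M_0l$.*

*Proof.* A period shorter than the prefix is even, since $\kappa_0\ne0$. We may therefore work with $G=G_t$. In this proof, words and cylinders refer to $G$ and the partition of $(0,\infty)$ by $E$.

Suppose the kneading sequence begins with $W^M$, where $W$ has length $l$ and is not a power of a shorter word, and $M\ge4$ is maximal. We must bound $M$. Let $t\in I'$, let $g=G^l$ on $[W]$, and use the coordinate $x=t-z$.

The points $x_j=g^j(0)$ are positive for $j\ge1$ and lie in $[W]$ for $j<M$. If $g$ were decreasing, $[0,x_1]$ would be invariant and $\kappa$ periodic. So $g$ is increasing. Let $p>0$ be the positive endpoint of $[W]$. Non-periodicity also gives $g(x)>x$ on $[0,p]$.

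The word $W$ occurs in $W^M$ only at multiples of $l$. By (E), the endpoint of $g([W])$ in $[0,x_1)$ is therefore $x=0$. Hence $\psi=g^{-1}$ is defined on $(0,g(p))$.

Put $p_j=\psi^j(p)$ for $0\le j<M$, so that $0<p_{M-1}<x_1$. By the same property of $W$, the orbit of $p_{M-1}$, up to its arrival in $E$, meets $(-p,p)$ only at the points $p_j$. Lemma 5.1 gives
$$p_j\ge\epsilon^jp.\tag{5.1}$$
By (2.2), the function $\sigma=(\psi')^{-1/2}$ satisfies
$$\sigma''\le-\sigma/(8x^2).\tag{5.2}$$
In particular, $\sigma$ is positive and concave. So $\psi'$ has uniformly bounded distortion at any definite relative distance from the ends of its domain.

**Step 1: $g(p)\ge(1+\delta)p_1$ for a uniform $\delta>0$.** Let $J_0=[0,p_1]$ and $J_i=G^i(J_0)$ for $i<l$. These intervals have disjoint interiors, since they follow distinct rotations of $W$. Let $J_j$ be the shortest, and let $w$ be the prefix of $W$ of length $j$.

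Suppose $j\ge1$. We claim that both components of $G^j([w])\setminus J_j$ have length at least $c|J_j|$, for a uniform $c<1$. By (E) there are two cases.

- The component ends at $G^a(t)$, where $t$ is the corresponding endpoint of $G^{j-a}([w])$. At time $j-a$ the component covers $J_0$, so at time $j$ it covers $J_a$.
- The component ends at $z=0$. The intervals $J_j$ and $G(J_j)$ have disjoint interiors. By (2.3) and $G(z)\le Cz$, we get $|J_j|\le C\operatorname{dist}(J_j,\{z=0\})$.

Let $\hat J\subset[w]$ be the preimage of the $c|J_j|$-neighborhood of $J_j$. If $j=0$, let $\hat J$ be that neighborhood itself, with $c$ small. By the Koebe principle, $\hat J\supset[0,(1+\delta)p_1]$.

Suppose $g(p)<(1+\delta)p_1$. Then $g(p)$ is not the point $z=0$. So $G^{l-a}(p)$ is the point $z=t$ for some $1\le a<l$. As above, $[p,g(p)]=g([p_1,p])$ contains $J_a$, and hence $J_a\subset\hat J$.

Since $p\in\hat J$, its first $j$ orbit points avoid $E$, so $a+j<l$. But then $J_{a+j}\subset G^j(\hat J)$ is shorter than $J_j$, a contradiction.

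**Step 2: a parabolic limit.** Rescale so that $p=1$. After decreasing $\delta$, we have $p_1\le1-\delta$. Indeed, if $p_1$ were close to $1$, Step 1 would show that $\psi$ maps a definite interval to the right of $1$ into the tiny interval $[p_1,1]$. Bounded distortion would make $\psi([1/2,1])$ tiny too. This contradicts $\psi(1/2)<1/2$.

We claim that for every $k$, if $M$ is large enough, then
$$Dg^i(p_{M-1})\le1\qquad(0\le i<k),\tag{5.3}$$
uniformly in $W$ and $t\in I'$.

Take any sequence of examples with $M\to\infty$. By (5.1), bounded distortion and $\psi(x)<x$, a subsequence converges in $C^1_{\rm loc}(0,1)$ to a diffeomorphism $\psi_\infty$. It satisfies $\psi_\infty(x)\le x$, and (5.2) holds for it as an inequality of distributions. The limits of the $p_j$, $j\geq 1$, form a positive non-increasing orbit. Let $x_*$ be its limit.

If $x_*=0$, then $0<\psi_\infty(x)\le x$ near $0$. But (5.2) and positivity force $\sigma_\infty(0+)=0$, so $\psi_\infty'(x)\to\infty$ as $x\to0$. This is impossible.

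So $x_*\in(0,1)$ is a fixed point. Since $\psi_\infty(x)\le x$, we have $\sigma_\infty(x_*)=1$, and $\sigma_\infty\ge1$ somewhere to the right of $x_*$. By strict concavity, $\sigma_\infty$ is strictly increasing on $(0,x_*]$.

Choose $x'<x_*$ so close to $x_*$ that its first $k$ iterates under $\psi_\infty$ are positive. Far along the subsequence, concavity gives $\sigma<1$ on $(0,x']$. Moreover, the first $k$ points of the $g$-orbit of $p_{M-1}$ lie in $(0,x']$. Since $g'=(\sigma\circ g)^2$, this proves (5.3).

**Step 3: transversality.** Undo the rescaling, and put $a=t-p_{M-1}$ and $b=t-p$. Then $0<\rho<1$ throughout $I$. So some $t\in I'$ has $|\dot\rho|\le1/|I'|$.

At this parameter, take a nonnegative bump at scale $p$ that equals $p$ for $0\le x\le(1-\delta)p$. Then $\Delta[b]=0$. All terms in the expansion of $\Delta[a]$ by (4.1) are nonnegative, and (5.3) gives $\Delta[a]\ge ckp$. Lemma 4.2 now bounds $k$, and hence $M$. ∎

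## 6. Orbits must pick up weight

Call a finite sequence $(F_j)$ *adapted* if each $t_j$ has itinerary $\kappa$ under $F_{j+1},F_{j+2},\dots$, for as long as the sequence lasts. Constant sequences with $t\in I$ are adapted.

**Lemma 6.1.** *For all $\epsilon>0$ and $N>1$ there is $c>0$ with the following property. Let $F_0,\dots,F_{2n-1}$ be adapted, and let $z_0\in Q$ have itinerary $w_0\dots w_{2n-1}$. If $\omega(z_0,[w_0\dots w_{n-1}])\le1-\epsilon$, then*
$$\sum_{j<2n}u(z_j)^N\ge c.$$

*Proof.* Write $u_j=u(z_j)$. We may assume all $u_j$ are small compared with $\epsilon$.

For $j\le m\le2n$, let $Z(j,m)$ be the cylinder of $w_j\dots w_{m-1}$ starting at time $j$. Let $P(j,m)$ be the harmonic measure, seen from $z_m$, of its image at time $m$. Then $P(m,m)=1$, and $P(0,m)\le1-\epsilon$ for $m\ge n$. Since
$$F_j(Z(j,m))=Z(j+1,m)\cap F_j(B_{w_j}),$$
inequality (2.1) gives
$$0\le P(j+1,m)-P(j,m)\le Cu_j.$$

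Suppose this increment is positive and $Z(j,m)\ne\emptyset$. Then $Z(j+1,m)$ contains the finite endpoint of $F_j(B_{w_j})$, which is $t_j$ or $0$. So one of the following holds:

1. $w_{j+1}\dots w_{m-1}$ is a prefix of $\kappa$.
2. $w_j\ne0$ and $w_{j+1}=\dots=w_{m-1}=0$.

Whenever (1) or (2) holds, say that $j$ is *alive at $m$*. For each $m$, at most one other index contributes, namely the last $j$ with $Z(j,m)=\emptyset$. Its contribution is small. Therefore
$$\sum_{j\text{ alive at }m}u_j\ge c\qquad(n\le m\le2n).$$
Let $\lambda_j$ be the number of $m\in(j,2n]$ at which $j$ is alive. Summing over $m$ gives $\sum u_j\lambda_j\ge cn$.

If $\lambda_j\ge a$, then $j$ is alive at $j+a$. Two such indices of the first kind differ by at least $a/(2M_0)$, by Proposition 5.2. Two of the second kind differ by at least $a$. Hence
$$\#\{j:\lambda_j\ge a\}\le Cn/a\qquad(1\le a\le2n).$$
With $N^*=N/(N-1)$, it follows that $\sum\lambda_j^{N^*}\le Cn^{N^*}$. Hölder's inequality finishes the proof. ∎

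## 7. Itineraries separate quickly

Fix $t\in I'$. The closed arc $\mathcal A=\overline{B_0\cup\dots\cup B_{\kappa_0}}$ is forward invariant, and $F$ is Lipschitz on it in the spherical metric.

**Lemma 7.1.** *Distinct precritical points in $\mathcal A$ of order at most $n$, $n\ge1$, are at spherical distance at least $e^{-Cn}$.*

*Proof.* By Lemma 5.1 and induction on the order, such a point is at distance at least $e^{-Cn}$ from $t$. The same holds for its distance from the fixed point $0$, because $F$ is Lipschitz.

It suffices to consider two adjacent points. Iterate until one reaches $E\cup\{\infty\}$. If they are not then a definite distance apart, one or two further steps send that point to $0$ or $t$, while the other is still precritical. The Lipschitz bound gives the result. ∎

Lemma 5.1 also has the following consequence. Let $Z\subset B_{\kappa_0}$ be an interval containing $t$, and let $a\in Z$ be a precritical point whose later orbit avoids $Z$. Then $Z$ lies to the right of $b$, so
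$$d_Z(t,a)\ge\Big|\log\frac{a^2-b^2}{t^2-b^2}\Big|\ge c.\tag{7.1}$$

**Proposition 7.2.** *There is $C$ such that, for $m\ge2$, the itineraries of $0,v_0,\dots,v_m$ differ pairwise within their first $\nu(m)=\lceil Cm\log m\rceil$ symbols.*

*Proof.* It suffices to show that if $\kappa$ has period $l$ on the positions $[i,i+n)$, then
$$n\le C(i+l\log2l).$$
Double $l$, so that the periodic block is a square and its inverse branch preserves orientation. Extend the periodic stretch to the left as far as possible. If it reaches $i=0$, apply Proposition 5.2. Otherwise $\kappa$ begins with $VW^M$, where $|V|=i$, $|W|=l$, $M=\lfloor n/l\rfloor$, and
$$\kappa_{i-1}\ne\kappa_{i-1+l}.\tag{7.2}$$

**Case 1: $W=0\dots0$.** By (2.3), the number of zeros following the first symbol of a point $x\in B_k$, $1\le k\le\kappa_0$, lies between $c\log(1/h)-C$ and $C\log(1/h)+C$, where $h=\operatorname{dist}(x,\pi\mathbb N)$.

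So $v_{i-1}$ is within $Ce^{-cn}$ of some $p\in\pi\mathbb N$, while $v_0,\dots,v_{i-2}$ are at distance at least $e^{-Ci}$ from $p$. For $i=1$ this already bounds $n$.

For $i>1$, let $Z=[\kappa_0\dots\kappa_{i-2}]$. If $n/i$ is large, (E) shows that $p$ lies in $F^{i-1}(Z)$ and is hyperbolically close to $v_{i-1}$ in that interval. Its preimage $a\in Z$ has order $i-1$, so the later orbit of $a$ avoids $Z$. This contradicts (7.1).

**Case 2: $W\ne0\dots0$.** Put $U_j=[W^j]$ and $j_0=M_0+1$. We may assume $M>j_0$.

By (E) and Proposition 5.2, $U=U_{j_0}$ contains no endpoint of $D_W$. It meets $D_W$, so $U\subset D_W$. Thus $\psi=\phi_W$ maps $U_j$ onto $U_{j+1}$ for $j\ge j_0$. The intervals $U$ and $\psi(U)$ have no common endpoint, since such an endpoint would be periodic and precritical. By Lemma 7.1,
$$\operatorname{diam}_U\psi(U)\le Cl.$$

We claim that $\Phi=\psi^{2j_0}$ contracts $d_U$ by a uniform factor less than $1$. By reflection in the coordinate $z^2$, $\Phi$ is a self-map of the union of $U$ with the two half-planes. If its hyperbolic derivative at a point of $U$ were close to $1$, it would be close to an automorphism on a large hyperbolic ball. There would then be $\zeta\in Q$ such that $\|D\Phi(\zeta)\|$ is close to $1$ and $z_0=\Phi(\zeta)$ satisfies $\omega(z_0,U)\le3/4$.

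Removing a point at distance $D$ increases the hyperbolic density by a factor at least $1+ce^{-2D}$. By (2.1), there is therefore a fixed $N'>1$ with
$$\|D\Phi(\zeta)\|\le\exp\Big(-c\sum_{j<2j_0l}u(z_j)^{N'}\Big).$$
Lemma 6.1, applied with $n=j_0l$, bounds the right side away from $1$. This proves the claim.

Put $M'=j_0+\lceil i/l\rceil$, and suppose $M>M'$. Then
$$\operatorname{diam}_{U_{M'}}U_M\le Cl\,e^{-c(M-M')}.$$
By (7.2), no $v_j$ with $j<i$ lies in $U_{M'}$. So (E) gives $U_{M'}\subset D_V$. Let $Z=[VW^{M'}]$, and let $a$ be an endpoint of $[VW^M]$. Pulling back along $V$ gives
$$d_Z(t,a)\le Cl\,e^{-c(M-M')}.$$

The later orbit of $a$ avoids $Z$. Otherwise $VW^{M'}$ would occur in $VW^M$ at a position $j\ge1$, giving
$$\kappa_{i-1}=\kappa_{j+i-1}=\kappa_{j+i-1+l}=\kappa_{i-1+l},$$
contrary to (7.2). Now (7.1) yields $M-M'\le C\log2l$. ∎

## 8. Proof of Theorem C

Take distinct $t,\tilde t\in I'$. By Proposition 7.2, $\kappa$ determines the order of the points $0,v_0,v_1,\dots$. Let $K_n$ be the extremal dilatation between the configurations $\{0,\infty,v_0,\dots,v_n\}$ of the two maps.

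**Lemma 8.1.** $\log K_n\le C\log n$ *for $n\ge2$.*

*Proof.* We first show that the points of either configuration are at least $e^{-Cn^2}$ apart. The closed subarc of $\mathcal A$ from $v_i$ to another marked point contains a precritical point $p$ of order at most $\nu(n)$. For some $1\le k\le\nu(n)+2$, we have $F^k(p)\in\{0,t\}$. This point and $v_{i+k}$ are separated by a precritical point of order at most $\nu(n+k)$. So the subarc contains two distinct precritical points of order at most $Cn^2$, and Lemma 7.1 applies.

Consequently, in the $z^2$-sphere, every annulus that avoids the marked points and has at least two of them on each side has modulus at most $Cn^2$.

Normalize the Teichmüller differential to have area $1$ on $Q$. A horizontal strip of width $h$ and length $\ell$ doubles to such an annulus, of modulus $h/2\ell$. Since $h\ell\le1$, we get $h\le Cn$. Applying the same argument after stretching shows that each vertical strip has width at most $Cn/\sqrt{K_n}$.

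A horizontal and a vertical strip meet in area at most the product of their widths. There are $O(n^2)$ pairs, so $1\le Cn^4/\sqrt{K_n}$. ∎

**Lemma 8.2.** *There is $\epsilon>0$ with the following property. Let $X\subset\partial Q$ be a finite set of at least four points containing $0$, $\infty$ and the poles of $q\in\mathcal Q$. Call $z$ bad if $\omega(z,J)>1-\epsilon$ for some open arc $J$ containing at most one point of $X$. Then the bad points have $|q|$-mass at most $\|q\|/4$.*

*Proof.* It suffices to consider the arcs $J$ bounded by the two neighbors of a point of $X$. In the $z^2$-sphere, map the union of $J$ and the two half-planes onto $|\operatorname{Im}\zeta|<\pi$, sending $J$ to $\mathbb R$ and its marked point to $0$. Then $\omega(\cdot,J)=1-|\operatorname{Im}\zeta|/\pi$, and $q$ is holomorphic except for at most a simple pole at $0$. The mean value inequality on unit boxes gives
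$$\int_{\omega(\cdot,J)>1-\epsilon}|q|\le C\sqrt\epsilon\int_{\omega(\cdot,J)>1/2}|q|.$$
Since $\sum_J\omega(z,J)=2$, the regions on the right overlap at most three times. ∎

### Pulling back the geodesic

Let $(x_0,\dots,x_m)$ be ordered like $(v_0,\dots,v_m)$, including relative to $0$. Its *pull-back* $(x_0',\dots,x_{m-1}')$ is defined by
$$x_i'\in B_{\kappa_i},\qquad F_{x_0}(x_i')=x_{i+1}.$$
The pull-back exists and is again correctly ordered. It does not change if the original configuration is rescaled. A true singular orbit pulls back to its own initial segment.

Join the two orbits $(v_0,\dots,v_n)$ by the Teichmüller geodesic $x^n(\tau)$, scaled so that $x_0^n(\tau)\in I$. Let $x^{n-1},\dots,x^0$ be its successive pull-backs. Then $x_0^0(\tau)$ runs from $t$ to $\tilde t$. For each $\tau$, the parameters $t_j=x_0^{j+1}\in B_{\kappa_0}$ define an adapted sequence. We enlarge $T$ to include $B_{\kappa_0}$.

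Put $q_0=\mathbf e_{x_0^0}-\mathbf e_{\pi/2}$ and $q_{j+1}=(F_j)_*q_j$. Then $\|q_0\|\le C$. For $j\ge1$, $q_j$ is a combination of the $\mathbf e_{x_i^j}$. Differentiating the definition of the pull-back gives
$$\frac d{d\tau}\log x_i^j=\beta(x_i^j)\,\frac d{d\tau}\big(\log x_{i+1}^{j+1}-\log x_0^{j+1}\big).$$
By (2.4), $\frac d{d\tau}\log x_0^0$ is therefore the pairing of $q_n$ with the velocity of the geodesic. Hence
$$|\log(t/\tilde t)|\le C\log K_n\cdot\sup_\tau\|q_n\|.\tag{8.1}$$

### Decay of the differentials

Put $m_0=2$ and $m_{i+1}=m_i+2\nu(m_i)$. Then $\log m_k\le Ck^2$ for $k\ge1$. Take $n=m_k$, fix $\tau$, and set
$$a_i=\|q_{m_i}\|,\qquad b_i=\sum_{m_i\le j<m_{i+1}}\int_Qu^N|q_j|.$$

Fix $i<k$. The measure $|q_{j+1}|$ is at most the push-forward of $|q_j|$. Multiplying the density ratios along orbits gives functions
$$1=\Pi_{m_i}\ge\Pi_{m_i+1}\ge\dots\ge0$$
such that $|q_j|$ is the push-forward of $\Pi_j|q_{m_i}|$.

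At time $m_i$, a cylinder of length $\nu(m_i)$ contains at most one marked point, by Proposition 7.2. So Lemma 6.1 applies to almost every point that is not bad in the sense of Lemma 8.2. Therefore
$$b_i\ge c\int_{\text{not bad}}\Pi_{m_{i+1}}|q_{m_i}|\ge c\,(a_{i+1}-a_i/4).$$

Theorem 3.1, applied after extending the sequence of maps arbitrarily, gives $\sum_{j\le i<k}b_i\le Ca_j$. Combining the two inequalities, we obtain
$$\sum_{j\le i\le k}a_i\le Ca_j\qquad(0\le j\le k).$$
The $a_i$ are non-increasing, so they halve after a bounded number of steps. Thus $a_k\le Ce^{-ck}$, uniformly in $\tau$. By (8.1) and Lemma 8.1,
$$|\log(t/\tilde t)|\le Ck^2e^{-ck}\longrightarrow0.$$
This contradicts $t\ne\tilde t$ and proves Theorem C. ∎

## 9. Proofs of Theorems A and B

### Proof of Theorem A

Since $f_{-\lambda}^2=f_\lambda^2$, it suffices to treat the positive half-axes. Three ranges are elementary.

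- For $|\lambda|<1$, the origin attracts an asymptotic value, hence both by symmetry.
- For real $\lambda>1$, we have $f_\lambda(iy)=i\lambda\tanh y$, and the asymptotic values converge to attracting fixed points.
- For $\lambda=it$ with $1<t<\pi/2$, the $G_t$-orbit of $t$ decreases to a positive fixed point. It is attracting by the minimum principle.

Now suppose that an open interval $I\subset(\pi/2,\infty)$ contains no hyperbolic parameter.

**Every parameter in $I$ is regular.** Suppose first that the orbit of $t_0\in I$ first meets $E$ at a pole $G_{t_0}^n(t_0)$. By flatness, for $t$ near $t_0$, the map $G_t^{n+1}$ contracts a fixed neighborhood of $t_0$ into itself. For $t\ne t_0$, the resulting cycle avoids the poles, by transversality. So these parameters are hyperbolic, a contradiction.

Suppose instead that the orbit of $t_0$ first meets $E$ at a zero of $\tan$. Then $G_{t_0}^m(t_0)=0$ for all large $m$. By transversality and (2.3), there are a nearby $t_1$ and such an $m$ with $G_{t_1}^m(t_1)\ge\pi/2$. By continuity, the orbit of some intermediate parameter hits a pole. We have just excluded this.

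By continuity, $\kappa$ is constant on $I$. By Theorem C, it is periodic.

**A neutral cycle persists.** Let $g$ be the iterate of $G_t$ given by twice the period of the kneading sequence. It is strictly increasing on the interval of points with itinerary $\kappa$, and $g(t)<t$. Hence $g^j(t)$ decreases strictly to a fixed point with multiplier in $(0,1]$. Since $t$ is not hyperbolic, the multiplier is $1$.

The pairs $(t,x)$ with $x$ a neutral periodic point of $G_t$ lie in countably many points and analytic arcs of such pairs. Their projections cover $I$. So over some subinterval there is an analytic family $x(t)$ of periodic points with fixed minimal period $p$ and constant multiplier $\pm1$. Take $x$ to be the largest point of its cycle. Then $x>\pi/2$, by (2.3).

**This is impossible.** Fix a parameter, and take $\chi$ supported so near $x$ that it vanishes near the rest of the cycle. If the multiplier is $1$, applying (4.1) around the cycle gives $\Delta[x]=\chi(x)+\Delta[x]$. This is absurd when $\chi(x)\ne0$.

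If the multiplier is $-1$, choose $\chi(xe^h)=h$ for small $h$. Then (4.1) gives $\Delta[x]=0$. Put $y=x(t)e^h$, with $h$ independent of $t$. We have $G_t^{2p}(y)=y\,e^{O(h^2)}$, and the parameter derivative of the exponent is also $O(h^2)$. The modulus of continuity of $\eta$ gives
$$\Delta[y]=o(1),\qquad\Delta[G_t^{2p}y]-\Delta[y]=o(h).$$
On the other hand, applying (4.1) twice around the cycle gives
$$\Delta[y]=2h+O(h^2)+(1+O(h))\,\Delta[G_t^{2p}y].$$
Hence $2h=o(h)$, a contradiction. ∎

### Proof of Theorem B

Suppose $t<\tilde t$. By Theorem C, some parameter between them is not regular. Choose one of least order $n$. Then $n>0$, and the first $n$ symbols are constant on $[t,\tilde t]$.

The function $v_n$ starts and ends in the same component of $(0,\infty)\setminus E$, and it crosses $E$ transversally. So it takes some value $p\in E$ at two distinct parameters.

The rest is Thurston's uniqueness argument. The two finite orbits $(v_0,\dots,v_n)$ are ordered alike. Both are fixed by the pull-back of Section 8, completed by setting $x_n'=p$. The dual of the derivative of this map is $F_*$.

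For $q\ne0$ we have $\|F_*q\|<\|q\|$. Indeed, equality would make $q(z+\pi)/q(z)$ positive, hence constant, hence equal to $1$. This is impossible for a nonzero rational function vanishing at infinity.

So the pull-back strictly shortens the geodesic between the two configurations, unless they are proportional. Since both are fixed, they must be proportional. But proportional configurations have the same pull-back, so the two parameters coincide. This is a contradiction. ∎

## References

[ABF] M. Astorg, A. M. Benini, N. Fagella, *Bifurcation loci of families of finite type meromorphic maps*, arXiv:2107.02663.

[CJK1] T. Chen, Y. Jiang, L. Keen, *Cycle doubling, merging and renormalization in the tangent family*, arXiv:1708.01808.

[CJK2] T. Chen, Y. Jiang, L. Keen, *Accessible boundary points in the shift locus of a family of meromorphic functions with two finite asymptotic values*, arXiv:2001.11454.

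[CJK3] T. Chen, Y. Jiang, L. Keen, *Transversality at virtual centers*, arXiv:2610.28433.

[CS] T. Clark, S. van Strien, *Quasisymmetric rigidity in one-dimensional dynamics*, arXiv:1805.09284.

[DH] A. Douady, J. H. Hubbard, *A proof of Thurston's topological characterization of rational functions*, Acta Math. 171 (1993).

[GL] F. Gardiner, N. Lakic, *Quasiconformal Teichmüller Theory*, AMS, 2000.

[GS] J. Graczyk, G. Świątek, *Generic hyperbolicity in the logistic family*, Ann. of Math. 146 (1997).

[HSS] J. H. Hubbard, D. Schleicher, M. Shishikura, *Exponential Thurston maps and limits of quadratic differentials*, J. Amer. Math. Soc. 22 (2009).

[KK] L. Keen, J. Kotus, *Dynamics of the family λ tan z*, Conform. Geom. Dyn. 1 (1997).

[KSS] O. Kozlovski, W. Shen, S. van Strien, *Density of hyperbolicity in dimension one*, Ann. of Math. 166 (2007).

[L] M. Lyubich, *Dynamics of quadratic polynomials, I–II*, Acta Math. 178 (1997).

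[LS] G. Levin, G. Świątek, *Dynamics and universality of unimodal mappings with infinite criticality*, arXiv:math/0306033.

[LSS] G. Levin, W. Shen, S. van Strien, *Positive transversality via transfer operators and holomorphic motions with applications to monotonicity for interval maps*, arXiv:1902.06732.

[MS] W. de Melo, S. van Strien, *One-Dimensional Dynamics*, Springer, 1993.

[RS] L. Rempe-Gillen, S. van Strien, *Density of hyperbolicity for classes of real transcendental entire functions and circle maps*, Duke Math. J. 164 (2015).

[St] K. Strebel, *Quadratic Differentials*, Springer, 1984.
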